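\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ZL}{\mathcal{Z}_L}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Cut}{Cut}

\title[The Degree of Presburger Arithmetic With Powers]{Presburger Arithmetic With Predicates For Powers Has the Degree of the Halting Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hieronymi and Schulz proved that the theory of \((\Z,+,<,k^{\N},\ell^{\N})\) is undecidable for multiplicatively independent \(k\) and \(\ell\). We show that it is Turing equivalent to the halting problem, and that this remains true when any number of further bases are added. The main step is that every definable function is \(O(\|x\|^{1+\eps})\). It follows that all definable sets are decidable in polynomial time and that arithmetic is not interpretable. We also give a complete axiomatization, and we show that the theory of an expansion of \((\N,+)\) by finitely many automatic subsets of \(\N\) has degree \(\mathbf{0}\), \(\mathbf{0}'\) or \(\mathbf{0}^{(\omega)}\). All results are unconditional.
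\end{abstract}

\maketitle

\section{Introduction}

The first-order theory of \((\Z,+,<)\) is decidable by the classical theorem of Presburger \cite{Presburger}. By the work of B\"uchi \cite{Buchi}, it stays decidable when we add the set \(\ell^{\N}\) of powers of one integer \(\ell\ge 2\), or even the function \(V_\ell\) that sends a nonzero integer to the largest power of \(\ell\) dividing it; see Bruy\`ere et al.\ \cite{BHMV}. This paper is about the structures
\[\ZL := (\Z,+,-,0,1,<,(\ell^{\N})_{\ell\in L}), \qquad L\subseteq \Z_{\ge 2},\]
in which several bases are present at once.

Let \(k\) and \(\ell\) be multiplicatively independent. Villemaire \cite{Villemaire} defined multiplication from addition, \(V_k\) and \(V_\ell\), and B\`es \cite{Bes} replaced \(V_\ell\) by \(\ell^{\N}\). The resulting theories therefore have the Turing degree \(\mathbf{0}^{(\omega)}\) of true arithmetic. The case of two sets of powers stayed open until Hieronymi and Schulz \cite{HS} reduced the halting problem to the theory of \(\mathcal{Z}_{\{k,\ell\}}\). Their method was extended to many other sequences by Karimov, Nieuwveld and Ouaknine \cite{KNO}. For powers, later work has concentrated on fragments and reducts. Karimov, Luca, Nieuwveld, Ouaknine and Worrell \cite{KLNOW} decide the existential theory of \(\mathcal{Z}_{\{k,\ell\}}\), while Reid \cite{Reid} shows that its \(\exists\forall\)-theory is undecidable. Hieronymi, Reitmeir and Wang \cite{HRW} axiomatize the universal theory of \(\ZL\). They also axiomatize the full theory of its reduct without the order, and show that this theory is decidable for two bases.

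Much less is known about the full theory with the order. The closest result to ours is the theorem of Schulz \cite{Schulz} that \(\ZL\) does not define multiplication. His proof applies equally to the expansion of \(\ZL\) by \emph{all} relations on the powers. It thus says nothing about the structure induced on the powers, which is where the halting problem is encoded. In particular, it leaves open whether \(\ZL\) interprets arithmetic, whether its definable sets are computable, and where between \(\mathbf{0}'\) and \(\mathbf{0}^{(\omega)}\) the degree of its theory lies.

We answer these three questions. If \(L\) is computable and contains two multiplicatively independent elements, then \emph{the theory of \(\ZL\) is Turing equivalent to the halting problem} (Theorem \ref{thm:degree}). This covers \(L=\{2,3\}\) as well as \(L=\Z_{\ge 2}\). So neither more quantifier alternations nor more bases lead beyond the degree of the \(\exists\forall\)-theory of two bases. The reason is a growth theorem: for every \(L\), every definable \(f\colon \Z^n\to\Z\) and every \(\eps>0\), there is a constant \(C\) with
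\[|f(x)|\le C(1+\|x\|)^{1+\eps}\]
(Theorem \ref{thm:growth}). Hence, although the theory is undecidable, each definable set can be decided in polynomial time. Moreover, \(\ZL\) interprets no pairing function, no infinite integral domain and no model of Robinson arithmetic.

We also axiomatize the full theory of \(\ZL\) (Theorem \ref{thm:axioms}), which is the case not treated in \cite{HRW}. Finally, we combine our results with those of B\`es \cite{Bes} and of Bell, Block Gorman and Schulz \cite{BBS} to determine the degree of every expansion of \((\N,+)\) by finitely many automatic subsets of \(\N\), in arbitrary bases (Theorem \ref{thm:trichotomy}). Exactly three degrees occur.

With three or more bases, one meets the open problem of whether the numbers \(1/\log\ell\) are linearly independent over \(\mathbb{Q}\); compare \cite[Section 3.3]{HRW}. Our proof needs no information about this. It has three parts.
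\begin{itemize}
\item A \emph{cut} is a tuple \(q\) of powers of similar size, one for each base, above which no unexpected cancellation occurs: a short signed sum of powers above \(q\) is either large compared to \(q\) or one of finitely many fixed combinations of the coordinates of \(q\). Only a bounded amount of information can pass through a cut.
\item Cuts \emph{recur}: for every large \(X\), there is a cut between \(X\) and \(X^{1+\eps}\) with almost the same proportions as a given one. We exclude long cancellations using the Subspace Theorem and short ones using Baker's theorem.
\item Recurrence lets us copy any finite piece of the structure to a place just above a given tuple \(x\). We choose a piece that realizes as many back-and-forth types as possible. Then every true existential statement about \(x\) has a witness inside or below the copy.
\end{itemize}
The last part is modelled on the composition method of Shelah \cite{Shelah} and on Sem\"enov's treatment of recurrent words \cite{Semenov}. The idea of avoiding unwanted configurations of powers by a measure estimate appears, for two bases and for the purpose of encoding computations, in \cite{HS}.

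Section \ref{sec:prelims} lists the results that we use. Section \ref{sec:cuts} proves that cuts recur, and Section \ref{sec:quantifiers} uses this to bound quantifiers. In Section \ref{sec:growth}, we derive the growth theorem and its consequences for definable sets. Section \ref{sec:theory} contains the degree, the axiomatization and the classification of automatic expansions.

\section{Notation and Preliminaries}
\label{sec:prelims}

As in \cite{HRW}, we have \(0\in\N\), the language of \(\ZL\) is \(\mathcal{L}_<\), the symbol \(U_\ell\) is interpreted as \(\ell^{\N}\), and \(D_m(x)\) abbreviates \(\exists y\,(my=x)\). We write \(\|\cdot\|\) for the maximum norm. If \(b=\ell^\rho\) with \(\ell\in L\) and \(\rho\ge1\), then ``\(x\in b^{\N}\)'' stands for \(U_\ell(x)\wedge D_{b-1}(x-1)\). The sets of powers of multiplicatively dependent bases are interdefinable \cite[Lemma 2.3]{HRW}.

We use two results from number theory. The first is a consequence of the Subspace Theorem. A \emph{subsum} always has at least one summand.

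\begin{fact}[Evertse \cite{Evertse}, van der Poorten and Schlickewei \cite{PS}]\label{fact:subspace}
Let \(S\) be a finite set of primes, and let \(x_1,\dots,x_n\) be nonzero integers all of whose prime factors lie in \(S\).
\begin{enumerate}
\item If \(x_1+\dots+x_n=0\) and no proper subsum vanishes, then the quotients \(x_i/x_j\) lie in a finite set that depends only on \(S\) and \(n\).
\item For every \(\eps>0\) there is \(c>0\), depending only on \(S\), \(n\) and \(\eps\), such that if no subsum vanishes, then \(|x_1+\dots+x_n|\ge c\max_i|x_i|^{1-\eps}\).
\end{enumerate}
\end{fact}

\begin{fact}[Baker's theorem, see \cite{BW}]\label{fact:baker}
For multiplicatively independent \(k,\ell\in\Z_{\ge2}\) there is \(C\) such that \(|k^m/\ell^n-1|\ge (m+n)^{-C}\) for all \(m,n\ge1\).
\end{fact}

The lower bound for the degree is known.

\begin{fact}[\cite{HS}; see also {\cite[Theorem A]{Reid}}]\label{fact:halting}
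If \(k\) and \(\ell\) are multiplicatively independent, then the halting problem reduces to the theory of \(\mathcal{Z}_{\{k,\ell\}}\).
\end{fact}

A subset of \(\N\) is \emph{\(k\)-automatic} if the base \(k\) expansions of its elements form a regular language. The next fact is needed only for Theorem \ref{thm:trichotomy}.

\begin{fact}\label{fact:automatic}
Let \(X\subseteq\N\) be \(k\)-automatic.
\begin{enumerate}
\item The theory of \((\N,+,V_k)\) is decidable, and this structure defines every \(\ell\)-automatic set for \(\ell\) multiplicatively dependent on \(k\) \cite{Buchi,BHMV}.
\item If \(X\) is not ultimately periodic, then \((\N,+,X)\) defines \(k^{\N}\) \cite{Bes}.
\item If \(k\) and \(\ell\) are multiplicatively independent, then \((\N,+,V_k,\ell^{\N})\) defines multiplication \cite{Bes}.
\item Either \((\N,+,k^{\N})\) defines \(X\), or \((\N,+,X)\) defines \(V_k\) \cite[Theorem 1.1]{BBS}.
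\end{enumerate}
\end{fact}

\section{Cuts}
\label{sec:cuts}

In this section, we fix a finite set \(B\subseteq\Z_{\ge2}\) of \(d\ge2\) pairwise multiplicatively independent bases and an integer \(r\ge1\). The letters \(c\) and \(C\) denote positive constants that depend only on \(B\) and \(r\) and may change from line to line.

Vectors in \(\R^B\) are multiplied coordinatewise. We write \(\Sigma v\) for the sum of the coordinates of \(v\), and \(\one\) for \((1,\dots,1)\). Let
\[\Gamma:=\prod_{b\in B}b^{\N},\qquad \sigma(g):=\log\frac{\max_b g_b}{\min_b g_b}\quad\text{for } g\in\Gamma.\]
We call \(g\in\Gamma\) \emph{balanced} if \(\sigma(g)<\log2\). Note that for fixed \(\lambda\), there are \(O(R)\) elements \(g\in\Gamma\) with \(\sigma(g)\le\lambda\) and with \(\log\|g\|\) in a given interval of length \(R\ge1\).

\subsection{Sparse Vectors}

\begin{definition}
A \emph{term of base \(b\)} is a number \(\pm b^n\) with \(n\in\N\), placed in the coordinate \(b\). A vector \(v\in\Z^B\) is \emph{sparse} if it is a sum of at most \(r\) terms. By \emph{the terms of \(v\)} we mean those of a fixed shortest such representation. Thus no non-empty set of terms of \(v\) of the same base has sum zero.
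\end{definition}

If \(a\) is sparse and \(q\in\Gamma\), then \(aq\) is sparse.

\begin{lemma}\label{lem:sparse}
\leavevmode
\begin{enumerate}
\item The terms of a sparse vector \(v\) have absolute value at most \(C\|v\|\). Hence, for \(T\ge1\), at most \(CT^r\) sparse vectors have norm at most \(e^T\).
\item For every \(\eps\in(0,1)\), all but finitely many sparse \(v\) satisfy \(|\Sigma v|\ge\|v\|^{1-\eps}\).
\end{enumerate}
\end{lemma}
\begin{proof}
(i) List the terms of base \(b\) as \(x_1,\dots,x_k\) with \(|x_1|\ge\dots\ge|x_k|\). Let \(i\) be least such that \(i=k\) or \(|x_{i+1}|<|x_i|/2r\). Since \(x_1+\dots+x_i\) is a nonzero multiple of \(x_i\), we get \(|v_b|\ge|x_i|/2\ge(2r)^{-r}|x_1|\).

(ii) Write \(\Sigma v\) as the sum of the terms of \(v\), and delete minimal vanishing subsums until none is left. Each deleted subsum contains terms \(\pm b^n\) and \(\pm b'^{\,n'}\) with \(b\ne b'\). By Fact \ref{fact:subspace}(i), their quotient lies in a finite set, and by multiplicative independence it determines \(n\) and \(n'\). So these two terms are bounded, and by the same fact so are all terms of that subsum. If \(\|v\|\) is large, the largest term therefore survives. It has absolute value at least \(\|v\|/r\), so Fact \ref{fact:subspace}(ii) with \(\eps/2\) gives the claim.
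\end{proof}

\begin{definition}[Cuts]\label{def:cut}
Let \(K\ge r\) be an integer. A vector \(a\in\Z^B\) \emph{spoils} \(q\in\Gamma\) if \(|\Sigma(aq)|\le r\|q\|\). We call \(q\) a \emph{cut} (for \(B\), \(r\), \(K\)) if it is balanced and no sparse \(a\) with \(\|a\|>K\) spoils it.
\end{definition}

By Lemma \ref{lem:sparse}(ii), the vector \(\one\) is a cut once \(K\) is large enough. Our goal is to find many more cuts.

\subsection{Long Cancellations}

For \(0<T_1<T_2\le\infty\), let \(E(T_1,T_2)\) be the set of \(t\in\R\) for which there is a sparse \(v\) with
\[|\Sigma v|\le re^t\qquad\text{and}\qquad T_1\le\log\|v\|-t<T_2.\]
We first show that such cancellations cannot cluster.

\begin{lemma}\label{lem:cluster}
Let \(m:=d2^d\) and \(W\ge2\). If \(T\) is sufficiently large, then no interval of length \(WT\) contains \(m\) points of \(E(T/W,T)\) with pairwise distances at least \(2T\).
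\end{lemma}
\begin{proof}
Suppose that there are such points for a sequence of values \(T\to\infty\). Let \(v^1,\dots,v^m\) be the corresponding sparse vectors, and put \(s_j:=\log\|v^j\|\). Then
\[T\le|s_i-s_j|\le(W+1)T\quad(i\ne j),\qquad|\Sigma v^j|\le re^{s_j-T/W}.\]
We pass to a subsequence along which the order of the \(s_j\) and the number, signs and bases of the terms of each \(v^j\) are constant. By Lemma \ref{lem:sparse}(i), we may also assume that \((s_j-\log|x|)/T\) converges in \([0,\infty]\) for each term \(x\) of \(v^j\). Call \(x\) \emph{leading} if the limit is \(0\), and let \(w^j\in\Z^B\) be the sum of the leading terms of \(v^j\). The largest term is leading, and \(w^j_b\neq0\) whenever there is a leading term of base \(b\). Since the other terms are exponentially smaller, there is \(\gamma>0\) with \(|\Sigma w^j|\le e^{s_j-\gamma T}\) for all \(j\) and all large \(T\).

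By the choice of \(m\), we can renumber so that \(w^1,\dots,w^k\) have the same support \(B'\neq\emptyset\), where \(k=|B'|\). Put
\[\Delta:=\det\bigl(w^j_b\bigr)_{j\le k,\,b\in B'},\qquad s:=s_1+\dots+s_k.\]
Adding all other columns to the first one shows that
\begin{equation}\label{eq:det}
|\Delta|\le e^{s-\gamma T+o(T)}.
\end{equation}
Expand \(\Delta\) into a bounded number of \emph{monomials}. Each monomial belongs to a bijection \(\pi\colon\{1,\dots,k\}\to B'\) and is, up to sign, a product of one leading term of \(v^j\) of base \(\pi(j)\) for each \(j\). Its absolute value is \(e^{s+o(T)}\). For \(b\in B'\), take the least absolute value of a leading term of base \(b\) in \(v^1,\dots,v^k\), and let \(G\) be the product of these \(k\) numbers. Dividing the monomials by \(G\) gives integers of absolute value at most \(e^{k(W+2)T}\).

If \(\Delta\neq0\), then we delete vanishing subsums and apply Fact \ref{fact:subspace}(ii) to the rest of \(\Delta/G\). This gives \(|\Delta|\ge e^{s-\eps k(W+2)T-o(T)}\) for each fixed \(\eps>0\), contradicting \eqref{eq:det}. So \(\Delta=0\) for all large \(T\).

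The vectors of prime exponents of the bases are pairwise non-proportional. A generic linear combination of \(p\)-adic valuations is therefore a homomorphism \(\nu\colon\mathbb{Q}^\times\to\R\) for which the numbers \(\kappa_b:=\nu(b)/\log b\) are pairwise distinct. On a monomial belonging to \(\pi\), it takes the value
\[\sum_{j=1}^k\kappa_{\pi(j)}s_j+o(T).\]
Let \(\pi_0\) be the bijection that orders the \(\kappa_{\pi_0(j)}\) in the same way as the \(s_j\). Undoing an inversion increases the displayed sum by at least \(T\min_{b\ne b'}|\kappa_b-\kappa_{b'}|\), so \(\pi_0\) beats every other bijection by at least this amount. Now partition the monomials into minimal vanishing subsums. By Fact \ref{fact:subspace}(i), the values of \(\nu\) within one part differ by \(O(1)\). Hence, for large \(T\), the monomials belonging to \(\pi_0\) form a union of parts. Their sum \(\pm\prod_jw^j_{\pi_0(j)}\) thus vanishes, which contradicts the definition of \(B'\).
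\end{proof}

\begin{lemma}\label{lem:clean}
Let \(\eps\in(0,1)\) and \(\beta\in(0,1/2)\). For all large \(N\), the interval \([N,(1+\eps)N]\) contains at least \(N^{1-2\beta}\) pairwise disjoint intervals of length at least \(N^\beta\) that do not meet \(E(N^\beta,\infty)\).
\end{lemma}
\begin{proof}
Fix an integer \(W\ge6m\) with \(W^{\beta/2}\ge2\). Call a half-open interval of length \(W^i\) \emph{clean} if it does not meet \(E(W^{i-1},\infty)\). Split a clean interval of length \(W^{i+1}\) into \(W\) pieces of length \(T=W^i\). If \(3m\) pieces met \(E(T/W,T)\), then taking every third of them would contradict Lemma \ref{lem:cluster}, provided that \(i\) is large. So at least \(W/2\ge W^{1-\beta/2}\) pieces are clean.

Let \(i_1\) be maximal with \(W^{i_1}\le\eps N\). We claim that \([N,N+W^{i_1})\) is clean for large \(N\). Indeed, if \(t\) lies in this interval and \(v\) is sparse with \(\log\|v\|\ge t+W^{i_1-1}\), then \(\log\|v\|\ge(1+\eps/2W^2)t\). So \(|\Sigma v|>re^t\) by Lemma \ref{lem:sparse}(ii).

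Let \(i_0\) be minimal with \(W^{i_0}\ge N^\beta\). Repeated splitting yields at least
\[\bigl(W^{i_1-i_0}\bigr)^{1-\beta/2}\ge\bigl(\eps W^{-2}N^{1-\beta}\bigr)^{1-\beta/2}\ge N^{1-2\beta}\]
clean intervals of length \(W^{i_0}\). As \(W^{i_0-1}<N^\beta\), they do not meet \(E(N^\beta,\infty)\).
\end{proof}

\subsection{Short Cancellations}

The elements of \(\Gamma\) need not be equidistributed in direction, for all we know. The next lemma shows that they at least do not concentrate near a hyperplane.

\begin{lemma}\label{lem:hyperplane}
There is \(\alpha\in(0,1)\), depending only on \(B\), with the following property. Let \(a\in\R^B\) be nonzero, let \(\eta>0\), and let \(I\) be an interval of length \(R\ge1\). Then the set \(X\) of balanced \(q\in\Gamma\) with
\[\log\|q\|\in I\qquad\text{and}\qquad|\Sigma(aq)|\le\eta\|a\|\|q\|\]
has at most \(CR(\eta^\alpha+R^{-\alpha})\) elements.
\end{lemma}
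\begin{proof}
Fix \(b_0\in B\), and let \(J\ge J_0\) be an integer, where \(J_0\) is a large constant. By Dirichlet's theorem, there is \(1\le n\le J^{d-1}\) such that \(n\log b_0/\log b\) is within \(1/J\) of an integer for every \(b\in B\). This gives \(h\in\Gamma\), all of whose coordinates exceed \(1\), with
\[\log\|h\|\le CJ^{d-1}\qquad\text{and}\qquad\sigma(h)\le C/J.\]
Put \(x:=h/\|h\|\). Then \(e^{-C/J}\le x_b\le1\), and \(|x_b-x_{b'}|\ge J^{-C}\) for \(b\ne b'\) by Fact \ref{fact:baker}.

We claim that there is a constant \(C_1\) such that if \(\eta\le J^{-C_1}\) and \(q\in X\), then fewer than \(d\) of the elements \(qh^j\) with \(0\le j<J\) lie in \(X\). Suppose that they do for \(j_1<\dots<j_d\). The vector \(y:=aq/(\|a\|\|q\|)\) then satisfies \(\|y\|\ge1/2\) and \(|\Sigma(yx^{j_i})|\le\eta\) for all \(i\). Up to sign, the determinant of the matrix \((x_b^{j_i})\) is the Vandermonde determinant of the \(x_b\) times a Schur polynomial in the \(x_b\). This polynomial is nonzero, has non-negative integer coefficients and has degree at most \(dJ\), so its value is at least \(c\). The determinant thus has absolute value at least \(J^{-C}\). Cramer's rule gives \(\|y\|\le d!\,J^C\eta\), which proves the claim.

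Assume \(\eta\le J^{-C_1}\), and consider the map \((q,j)\mapsto qh^j\) on \(X\times\{0,\dots,J-1\}\). Each fibre has fewer than \(d\) elements, by the claim applied to the pair in the fibre with the largest \(j\). On the image, \(\sigma\) is at most \(C\), and \(\log\|\cdot\|\) stays in an interval of length \(R+CJ^d\). Hence \(|X|J\le C(R+J^d)\).

Now take \(J:=\lfloor\min(R^{1/d},\eta^{-1/C_1})\rfloor\) and \(\alpha:=\min(1/d,1/C_1)\). If \(J\ge J_0\), we obtain \(|X|\le CR/J\), which suffices. Otherwise, the trivial bound \(|X|\le CR\) suffices.
\end{proof}

\begin{lemma}\label{lem:bohr}
For every \(\delta\in(0,1]\) there is \(R_0\) such that for each interval \(I\subseteq[R_0,\infty)\) of length \(R\ge R_0\), there are at least \(c\delta^{d-1}R\) elements \(g\in\Gamma\) with \(\sigma(g)<\delta\) and \(\log\|g\|\in I\).
\end{lemma}
\begin{proof}
Let \(\omega:=(\log b_0/\log b)_{b\ne b_0}\in(\R/\Z)^{d-1}\), let \(H\) be the closure of \(\Z\omega\), and let \(U\) be the open ball in \(H\) of radius \(\delta/(2\log\max B)\) around \(0\). Since \(C\delta^{1-d}\) translates of \(U\) cover \(H\), the Haar measure of \(U\) is at least \(c\delta^{d-1}\). The rotation of \(H\) by \(\omega\) is uniquely ergodic. So in every sufficiently long interval of integers, the proportion of \(n\) with \(n\omega\in U\) is at least half this measure. Each large such \(n\) gives a \(g\in\Gamma\) with \(g_{b_0}=b_0^n\) and \(\sigma(g)<\delta\).
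\end{proof}

\subsection{Recurrence}

\begin{theorem}\label{thm:recurrence}
Let \(K\ge r\), let \(z\) be a cut, and let \(\delta,\eps\in(0,1)\). For all sufficiently large \(N\), there is \(g\in\Gamma\) such that \(\sigma(g)<\delta\), the vector \(gz\) is a cut, and \(N\le\log\|gz\|\le(1+\eps)N\).
\end{theorem}
\begin{proof}
Take \(\alpha\) from Lemma \ref{lem:hyperplane}, and put \(\mu:=2d/\alpha\) and \(\beta:=\alpha/(r+3)\). We are free to decrease \(\delta\). Call \(q=gz\) a \emph{candidate} if \(\sigma(g)<\delta\). For small \(\delta\), all candidates are balanced. We exclude the sparse vectors \(a\) that might spoil a candidate in four ranges.

\emph{Range 1: \(K<\|a\|\le\delta^{-\mu}\).} We show that if \(\delta\) is small, then no such \(a\) spoils any candidate \(q\). We have
\[\frac{|\Sigma(aq)|}{\|q\|}\ge\frac{|\Sigma(az)|}{\|z\|}-C\delta\|a\|.\]
By Lemma \ref{lem:sparse}(ii) applied to \(az\), the first term on the right is at least \(\|a\|^{1-1/(2\mu)}\) for large \(\|a\|\). The second is at most \(C\|a\|^{1-1/\mu}\). So there is \(K_1\), independent of \(\delta\), such that the right-hand side exceeds \(r\) whenever \(K_1<\|a\|\le\delta^{-\mu}\). For the finitely many \(a\) with \(K<\|a\|\le K_1\), it exceeds \(r\) for small \(\delta\) because \(z\) is a cut.

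\emph{Range 2: \(\|a\|>\exp(2N^\beta)\).} Consider the intervals given by Lemma \ref{lem:clean}. If such an \(a\) spoils a balanced \(q\), then \(v=aq\) witnesses that \(\log\|q\|\in E(N^\beta,\infty)\). So \(\log\|q\|\) lies in none of these intervals.

For the other two ranges, we sum Lemma \ref{lem:hyperplane} over \(a\), with \(\eta=r/\|a\|\). By Lemma \ref{lem:sparse}(i), the sum of \(\|a\|^{-\alpha/2}\) over all nonzero sparse \(a\) converges. So for \(Y,T\ge1\) and an interval \(I\) of length \(R\ge1\), at most
\begin{equation}\label{eq:spoiled}
CR\bigl(Y^{-\alpha/2}+T^rR^{-\alpha}\bigr)
\end{equation}
balanced \(q\) with \(\log\|q\|\in I\) are spoiled by a sparse \(a\) with \(Y<\|a\|\le e^T\).

\emph{Range 3: \(N^2<\|a\|\le\exp(2N^\beta)\).} By \eqref{eq:spoiled}, these vectors spoil at most \(CN^{1+r\beta-\alpha}=CN^{1-3\beta}\) balanced \(q\) with \(\log\|q\|\in[N,2N]\). Lemma \ref{lem:clean} provides \(N^{1-2\beta}\) disjoint intervals. So for large \(N\), one of them, say \(I\), has the property that no balanced \(q\) with \(\log\|q\|\in I\) is spoiled by a sparse \(a\) with \(\|a\|>N^2\). Let \(R\ge N^\beta\) be its length.

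\emph{Range 4: \(\delta^{-\mu}<\|a\|\le N^2\).} By \eqref{eq:spoiled}, these vectors spoil at most
\[CR\bigl(\delta^d+(2\log N)^rN^{-\alpha\beta}\bigr)\]
candidates \(q\) with \(\log\|q\|\in I\). On the other hand, \(\log\|gz\|\) is within \(1\) of \(\log\|g\|+\log\|z\|\) when \(\sigma(g)<\delta\). So by Lemma \ref{lem:bohr}, there are at least \(c\delta^{d-1}R\) such candidates for large \(N\). The constants \(c\) and \(C\) do not depend on \(\delta\). If we first fix \(\delta\) small enough and then take \(N\) large, some candidate with \(\log\|q\|\in I\) is not spoiled in any of the four ranges. It is the required cut.
\end{proof}

\section{Bounding Quantifiers}
\label{sec:quantifiers}

In this section, \(L\) is a set of at least two pairwise multiplicatively independent bases.

\subsection{Power Formulas}

\begin{definition}
Let \(B=\{\ell^\rho:\ell\in L_0\}\), where \(\rho\ge1\) and \(L_0\subseteq L\) is finite with \(|L_0|\ge2\). A \emph{power formula over \(B\) of weight \(r\)} is a formula
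\[Q_1p_1\in b_1^{\N}\ \cdots\ Q_np_n\in b_n^{\N}\ \ \theta(x,p_1,\dots,p_n)\]
with \(Q_i\in\{\exists,\forall\}\) and \(b_i\in B\), where \(\theta\) is a Boolean combination of inequalities \(t>0\) and congruences \(D_m(t)\) for integer affine forms \(t\). We require that the absolute values of the coefficients of each \(t\), including the constant term, sum to at most \(r\), and that \(b^2\equiv b\pmod m\) for all \(b\in B\) and all moduli \(m\) that occur.
\end{definition}

The following is a syntactic version of an argument of Friedman and Miller \cite{FM}, which Schulz \cite{Schulz} adapted to the integers.

\begin{lemma}\label{lem:normal}
In \(\ZL\), every formula is equivalent to a power formula.
\end{lemma}
\begin{proof}
First consider prenex formulas whose quantifiers range over sets \(\ell^{\N}\) with \(\ell\in L\), and whose matrix consists of inequalities and congruences. Up to equivalence, they include the atomic formulas and are closed under Boolean operations. We show that they are closed under \(\exists y\).

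Let \(\varphi(x,y)\) be such a formula, with bound variables \(p\). Scale the atoms so that \(y\) only occurs with coefficients \(\pm e\), replace \(ey\) by \(y\), and add the conjunct \(D_e(y)\). Each inequality containing \(y\) now compares \(y\) with one of finitely many forms \(t_i(x,p)\). Include the zero form among them, and let \(m\) be a common multiple of the moduli. Let \(S(x)\) be the set of all values \(t_i(x,p)\), where each entry of \(p\) ranges over its set of powers.

Suppose that \(\varphi(x,y)\) holds, and let \(s\in S(x)\) be nearest to \(y\). If \(|y-s|>m\), move \(y\) towards \(s\) by a multiple of \(m\) until \(0<|y-s|\le m\), without passing \(s\). This changes the truth value of no atom, for any \(p\). Hence \(\exists y\,\varphi(x,y)\) is equivalent to
\[\bigvee_i\bigvee_{|j|\le m}\exists p'\ \varphi\bigl(x,t_i(x,p')+j\bigr),\]
where \(p'\) is a new tuple of variables ranging over powers.

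Finally, given a formula of this kind, choose \(\rho\) such that \(\ell^\rho\) is idempotent modulo all its moduli, for each of its bases \(\ell\). Then rewrite its quantifiers using
\begin{equation}\label{eq:split}
\ell^{\N}=\bigcup_{j<\rho}\ell^j(\ell^\rho)^{\N}.\qedhere
\end{equation}
\end{proof}

For the rest of this section, we fix \(B\) and \(r\), and \(K\ge r\) such that \(\one\) is a cut. Power formulas are over \(B\) and of weight \(r\).

\subsection{Back and Forth}

We regard each power as labelled with its base. For a cut \(q\), let \(P_q\) be the set of powers \(p\in b^{\N}\) with \(b\in B\) and \(p\ge q_b\). If \(g\in\Gamma\) and \(p\) has base \(b\), we put \(gp:=g_bp\).

Let \(p=(p_1,\dots,p_k)\) be a tuple from \(P_q\), and let \(\lambda\in\Z^k\) satisfy \(\sum|\lambda_i|\le r\). Define \(a\in\Z^B\) by
\[a_b:=\frac{1}{q_b}\sum_{p_i\text{ of base }b}\lambda_ip_i.\]
Then \(a\) is sparse and \(\Sigma(aq)=\sum\lambda_ip_i\). The \emph{class} of \((\lambda,p)\) at \(q\) is the vector \(a\) if \(\|a\|\le K\), and the sign of \(\sum\lambda_ip_i\) otherwise. In the second case, \(|\sum\lambda_ip_i|>r\|q\|\), since \(q\) is a cut.

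\begin{definition}
Let \(\tp_0(q;p)\) consist of the bases of the \(p_i\) and the map sending each \(\lambda\) to the class of \((\lambda,p)\) at \(q\). Recursively, let
\[\tp_{n+1}(q;p):=\{\tp_n(q;p,u):u\in P_q\}.\]
If \(p\) is the empty tuple, we write \(\tp_n(q)\).
\end{definition}

For fixed \(n\) and \(k\), there are only finitely many types. By induction, \(\tp_{n+1}(q;p)\) determines \(\tp_n(q;p)\).

\begin{lemma}\label{lem:transfer}
Let \(q\) be a cut whose coordinates all exceed \(1\), and let \(\varphi(x,p)\) be a power formula with \(n\) quantifiers. Let \(x\) be a tuple of integers with \(\|x\|\le\|q\|\), and let \(p\), \(p'\) be tuples from \(P_q\) with \(\tp_n(q;p)=\tp_n(q;p')\). Then \(\varphi(x,p)\) holds if and only if \(\varphi(x,p')\) does.
\end{lemma}
\begin{proof}
Let \(n=0\). All powers of base \(b\) in \(P_q\) are congruent to \(b\) modulo the moduli of \(\varphi\), so the congruences agree. An inequality has the form \(\sum\lambda_ip_i+t(x)>0\), where \(|t(x)|\le r\|q\|\). If the class of \((\lambda,p)\) is a vector, then \(\sum\lambda_ip_i=\sum\lambda_ip_i'\). Otherwise, both sums have the same sign and exceed \(r\|q\|\) in absolute value. So the inequalities agree as well.

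For the induction step, consider a witness or counterexample for the outermost quantifier. If it lies in \(P_q\), we match it using the definition of \(\tp_n\). Otherwise it is at most \(\|q\|\), and we append it to \(x\).
\end{proof}

Write \(q\prec q'\) if \(q_b<q_b'\) for all \(b\in B\). By Theorem \ref{thm:recurrence}, finitely many cuts always lie below a common cut. The next lemma copies the finite piece of the structure between two cuts.

\begin{lemma}\label{lem:copy}
Let \(q\prec q'\) be cuts. There is \(\delta>0\) such that the following holds whenever \(g\in\Gamma\), \(\sigma(g)<\delta\) and \(gq'\) is a cut.
\begin{enumerate}
\item The vector \(gq\) is a cut.
\item If \(\tp_n(q')=\tp_n(gq')\), then \(\tp_n(q;p)=\tp_n(gq;gp)\) for every tuple \(p\) from \(P_q\setminus P_{q'}\), including the empty tuple.
\end{enumerate}
\end{lemma}
\begin{proof}
Write \(q'=hq\), where \(h\in\Gamma\) has all coordinates at least \(2\). Let \(\mathcal{A}\) be the finite set of sparse \(a\) with \(\|a\|\le(K+r)\|h\|\). Choose \(\delta\) so small that \(\sigma(g)<\delta\) implies the following: \(gq\) is balanced, and for every \(a\in\mathcal{A}\) with \(\|a\|>K\), the number \(\Sigma(agq)\) has the sign of \(\Sigma(aq)\) and exceeds \(r\|gq\|\) in absolute value.

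Let \(a\) be any sum of at most \(r\) terms. Write \(a=ha^++a^-\), where \(ha^+\) collects the terms \(\pm b^j\) with \(b^j\ge h_b\). Then \(a^+\) is sparse and \(\sum_b|a^-_b|/h_b\le r/2\). If \(\|a^+\|\le K\), then \(a\in\mathcal{A}\). If \(\|a^+\|>K\), then \(\|a\|>2(K-r/2)\ge K\). In this case, as \(gq'\) is a cut, we also have
\[|\Sigma(a^+gq')|>r\|gq'\|\qquad\text{and}\qquad|\Sigma(a^-gq)|\le\tfrac r2\|gq'\|.\]
So \(\Sigma(agq)\) has the sign of \(\Sigma(a^+gq')\), and its absolute value exceeds \(\frac r2\|gq'\|\ge r\|gq\|\). This proves (i). Note that all of this also applies with \(\one\) in place of \(g\).

For (ii), let \(u\) and \(u'\) be tuples from \(P_{q'}\) and \(P_{gq'}\). We show by induction on \(n\) that
\[\tp_n(q';u)=\tp_n(gq';u')\quad\text{implies}\quad\tp_n(q;p,u)=\tp_n(gq;gp,u'),\]
where the two parts of the tuples may be interleaved in any fixed way. Let \(n=0\), fix \(\lambda\), and decompose the vectors \(a\) on the two sides as above. The part \(a^-\) comes from \(p\) or \(gp\) and is the same on both sides. The part \(a^+\) comes from \(u\) or \(u'\). If the common class of this upper part is a vector, then \(a\) is the same on both sides and lies in \(\mathcal{A}\), so the classes agree by the choice of \(\delta\). If it is a sign, then by the previous paragraph the class on both sides is this sign.

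For the induction step, we match a new element of \(P_q\setminus P_{q'}\) with its image under the bijection \(g\colon P_q\setminus P_{q'}\to P_{gq}\setminus P_{gq'}\). We match a new element of \(P_{q'}\) with one of \(P_{gq'}\) using the equality of the types of \(u\) and \(u'\). The other direction is symmetric.
\end{proof}

\subsection{Reflection}

For a cut \(z\) and \(\delta>0\), put
\[\mathcal{G}(z,\delta):=\{g\in\Gamma:\sigma(g)<\delta\text{ and }gz\text{ is a cut}\}.\]
These sets are unbounded by Theorem \ref{thm:recurrence}. By Lemma \ref{lem:copy}(i), any two of them contain a third. We say that a property holds for \emph{almost all} \(g\) if it holds throughout some \(\mathcal{G}(z,\delta)\). Finitely many such properties then hold simultaneously for almost all \(g\).

\begin{proposition}\label{prop:stable}
For every \(n\) and every cut \(q\), we have \(\tp_n(gq)=\tp_n(q)\) for almost all \(g\).
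\end{proposition}
\begin{proof}
The case \(n=0\) is trivial. Assume the statement for \(n\), and let \(q\) be a cut. As \(\tp_{n+1}(q)\) is finite, there is a cut \(q'\succ q\) with
\begin{equation}\label{eq:realized}
\tp_{n+1}(q)=\{\tp_n(q;p):p\in P_q\setminus P_{q'}\}.
\end{equation}
For almost all \(g\), we have \(\tp_n(gq')=\tp_n(q')\) by induction. Lemma \ref{lem:copy}(ii) then gives
\[\tp_{n+1}(q)\subseteq\tp_{n+1}(gq)\qquad\text{for almost all }g.\]
Call a cut \emph{rich} if its \(\tp_{n+1}\) has the largest cardinality that occurs among all cuts. If \(q\) is rich, then the above inclusion is an equality, so the statement holds for \(q\). Moreover, \(gq\) is then rich for almost all \(g\), so there are arbitrarily large rich cuts.

Now let \(q\) be any cut, and choose a rich cut \(q''\succ q\). For almost all \(g\), we have \(\tp_{n+1}(gq'')=\tp_{n+1}(q'')\), and hence \(\tp_{n+1}(gq)=\tp_{n+1}(q)\) by Lemma \ref{lem:copy}(ii).
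\end{proof}

\begin{proposition}\label{prop:reflection}
Let \(\varphi(x,p)\) be a power formula, where \(p\) is a single variable, let \(b\in B\), and let \(A\ge1\). There is an integer \(A'\ge A\) such that for almost all \(g\) and all integer tuples \(x\) with \(\|x\|\le A\|g\|\), if some \(p\in b^{\N}\) satisfies \(\varphi(x,p)\), then some \(p\in b^{\N}\) with \(p\le A'\|g\|\) does.
\end{proposition}
\begin{proof}
Let \(n\) be the number of quantifiers of \(\varphi\). Choose a cut \(q\) whose coordinates all exceed \(A\), choose \(q'\succ q\) as in \eqref{eq:realized}, and put \(A':=\|q'\|\). By Proposition \ref{prop:stable} and Lemma \ref{lem:copy}, almost all \(g\) satisfy
\[\tp_{n+1}(gq)=\tp_{n+1}(q)=\{\tp_n(gq;gu):u\in P_q\setminus P_{q'}\}.\]
Take such a \(g\), let \(\|x\|\le A\|g\|\le\|gq\|\), and suppose that \(p\in b^{\N}\) satisfies \(\varphi(x,p)\). If \(p\notin P_{gq}\), then \(p\le A'\|g\|\) already. Otherwise, \(\tp_n(gq;p)=\tp_n(gq;gu)\) for some \(u\in P_q\setminus P_{q'}\). Then \(gu\) has base \(b\), is at most \(A'\|g\|\), and satisfies \(\varphi(x,gu)\) by Lemma \ref{lem:transfer}.
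\end{proof}

\section{Definable Functions and Sets}
\label{sec:growth}

In this section, \(L\subseteq\Z_{\ge2}\) is arbitrary. Replacing dependent bases by one representative and adding a base if necessary, we may assume in the proofs that \(L\) is as in Section \ref{sec:quantifiers}.

\begin{theorem}\label{thm:growth}
Let \(f\colon\Z^n\to\Z\) be definable in \(\ZL\), and let \(\eps>0\). Then there is \(C\) such that \(|f(x)|\le C(1+\|x\|)^{1+\eps}\) for all \(x\in\Z^n\).
\end{theorem}
\begin{proof}
We may assume \(\eps<1\). By Lemma \ref{lem:normal}, the relation \(|f(x)|\le p\) is defined by a power formula over some \(B\). For every \(x\), it is satisfied by some power of a fixed \(b\in B\). Proposition \ref{prop:reflection} thus gives \(A'\) and a set \(\mathcal{G}(z,\delta)\) such that \(|f(x)|\le A'\|g\|\) whenever \(g\in\mathcal{G}(z,\delta)\) and \(\|x\|\le\|g\|\). For large \(\|x\|\), Theorem \ref{thm:recurrence} with \(N=\log(\|x\|\|z\|)\) provides \(g\in\mathcal{G}(z,\delta)\) with
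\[\|x\|\le\|g\|\le(\|x\|\|z\|)^{1+\eps}.\qedhere\]
\end{proof}

One cannot take \(\eps=0\) if \(L\) contains multiplicatively independent \(k\) and \(\ell\). Indeed, let \(f(x)\) be the largest power of \(k\) within distance \(|x|\) of a power of \(\ell\), which exists by Lemma \ref{lem:sparse}(ii). By Dirichlet's theorem, there are infinitely many pairs \((n,m)\) with \(0<|k^n-\ell^m|=O(k^n/n)\). Along these differences \(x\), the ratio \(f(x)/x\) is unbounded.

\begin{corollary}\label{cor:ptime}
Every subset of \(\Z^n\) that is definable in \(\ZL\) can be decided in polynomial time, with inputs written in binary.
\end{corollary}
\begin{proof}
Take a power formula that defines the set. The least witness or counterexample for its \(i\)-th quantifier (or \(0\) if there is none) is a definable function of \(x,p_1,\dots,p_{i-1}\). By Theorem \ref{thm:growth}, we may therefore bound all quantifiers by polynomials in \(\|x\|\). Each quantifier then ranges over \(O(\log(2+\|x\|))\) powers, each with \(O(\log(2+\|x\|))\) digits, and we can try all combinations.
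\end{proof}

The next proof follows the growth argument that Khoussainov, Nies, Rubin and Stephan \cite{KNRS} use for automatic structures.

\begin{corollary}\label{cor:interpret}
The structure \(\ZL\) does not interpret an infinite integral domain. No structure elementarily equivalent to \(\ZL\) interprets, even with parameters, a set \(X\) with at least two elements together with an injection \(X^2\to X\). In particular, none interprets a model of Robinson arithmetic.
\end{corollary}
\begin{proof}
Since \(\Z^k\) has a definable well-order, every set interpretable in \(\ZL\) can be identified with a definable \(X\subseteq\Z^k\). Let \(X_R:=\{x\in X:\|x\|\le R\}\). We claim that if \(|X|\ge2\), then there is no definable family of maps \(f_c\colon X^2\to X\) such that for every \(R\in\N\), some \(f_c\) is injective on \(X_R^2\).

Suppose that there is, and take the least suitable \(c\) for each \(R\). The largest norm of an element of \(f_c(X_R^2)\) is a definable function of \(R\), so it is at most \(R^{3/2}\) for large \(R\). Starting from a large \(R_0\) with \(|X_{R_0}|\ge2\), put \(R_{j+1}:=\lfloor R_j^{3/2}\rfloor\). Then \(|X_{R_{j+1}}|\ge|X_{R_j}|^2\), so
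\[2^{2^j}\le|X_{R_j}|\le(2R_j+1)^k=\exp\bigl(O((3/2)^j)\bigr),\]
which is false for large \(j\).

In an infinite integral domain, the maps \(f_c(x,y):=cx+y\) would form such a family, since only finitely many \(c\) fail to be injective on a given finite set. A single injection would form one as well. The existence of parameters for which given formulas interpret an injection is a first-order statement, so the second assertion follows. Finally, Robinson arithmetic interprets \(I\Delta_0\) \cite[Chapter V, Section 5]{HP}, in whose models \((x,y)\mapsto(x+y)^2+x\) is injective.
\end{proof}

\section{Complete Theory With Order}
\label{sec:theory}

\subsection{The Turing Degree}

\begin{theorem}\label{thm:degree}
Let \(L\subseteq\Z_{\ge2}\) be a computable set that contains two multiplicatively independent elements. Then the theory of \(\ZL\) is Turing equivalent to the halting problem.
\end{theorem}
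\begin{proof}
By Fact \ref{fact:halting}, it suffices to decide the theory with an oracle for the halting problem. Write a sentence \(\varphi\) in the form
\[\forall x_1\exists y_1\cdots\forall x_n\exists y_n\ \theta\]
with \(\theta\) quantifier-free. For \(C,H\in\N\), let \(\varphi_{C,H}\) be the statement obtained by restricting the quantifiers to
\[|x_i|\le H,\qquad|y_i|\le C\bigl(1+\|(x_1,\dots,x_i)\|\bigr)^2.\]
Its truth value is computable from \(\varphi\), \(C\) and \(H\). We claim that \(\varphi\) is true if and only if there is \(C\) such that \(\varphi_{C,H}\) holds for all \(H\).

If \(\varphi\) is true, then choosing least witnesses in a definable well-order of \(\Z\) gives definable Skolem functions \(y_i=f_i(x_1,\dots,x_i)\). Theorem \ref{thm:growth} provides \(C\). Conversely, suppose that \(C\) is as in the claim, and choose Skolem functions for each \(\varphi_{C,H}\). At a fixed argument, they take only finitely many values as \(H\) varies. So a subsequence converges pointwise, and the limits are Skolem functions for \(\varphi\).

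For given \(C\), the oracle decides whether \(\varphi_{C,H}\) holds for all \(H\). We search for a \(C\) that works for \(\varphi\) or for \(\neg\varphi\). By the claim, this search terminates and gives the correct answer.
\end{proof}

For such \(L\), the constant in Theorem \ref{thm:growth} cannot be computed from a formula defining \(f\). Otherwise we could bound the quantifiers of a sentence one after another and decide the theory. So the ineffectivity of our proof is unavoidable.

\subsection{Axioms}

Let \(L\) be a set of at least two pairwise multiplicatively independent bases, and let \(B\), \(r\), \(K\) range over the data allowed in Section \ref{sec:quantifiers}, with \(K\ge r\) arbitrary. The coordinates of \(aq\) for sparse \(a\) are signed sums of powers above \(q\). So Definition \ref{def:cut} is expressed by an \(\mathcal{L}_<\)-formula \(\Cut_{B,r,K}(q)\), whose only unbounded quantifiers are universal ones over at most \(r\) powers.

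We call a formula \emph{bounded} if it is built from atomic formulas, congruences and the formulas \(\Cut_{B,r,K}\) using Boolean connectives and quantifiers \(\exists y\,(|y|\le t\wedge\cdots)\), where \(t\) is a term without \(y\).

\begin{definition}\label{def:axioms}
Let \(T_<(L)\) be the \(\mathcal{L}_<\)-theory with the following axiom schemata:
\begin{enumerate}[label=(O\arabic*)]
\item the \emph{least number principle}: every non-empty set of non-negative elements that is definable with parameters has a least element,
\item the \emph{recurrence axioms}: for all \(B\), \(r\), \(K\), all \(z\in\Gamma\) and all integers \(k\ge1\), the sentence stating that if \(\Cut_{B,r,K}(z)\), then for every \(x\) there is \(g\in\Gamma\) with
\[\|g\|>x,\qquad k\max_bg_b<(k+1)\min_bg_b,\qquad\Cut_{B,r,K}(gz),\]
\item all sentences \(\forall x\,\theta(x)\) with \(\theta\) bounded that are true in \(\ZL\).
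\end{enumerate}
\end{definition}

By Theorem \ref{thm:recurrence}, we have \(\ZL\models T_<(L)\). For computable \(L\), the first two schemata are computable. Like the Mann axioms and inequality axioms of \cite{HRW}, the third one records true universal statements about the powers. It cannot be replaced by a computable schema, by Fact \ref{fact:halting}.

\begin{theorem}\label{thm:axioms}
The theory \(T_<(L)\) axiomatizes the theory of \(\ZL\).
\end{theorem}
\begin{proof}
The proof of Lemma \ref{lem:normal} uses the axioms of discretely ordered groups, division with remainder, the decomposition \eqref{eq:split} and the existence of a nearest element of \(S(x)\). The last follows from (O1), and the others follow from (O3). So it suffices to derive from \(T_<(L)\) every power sentence \(\varphi\) that is true in \(\ZL\).

Suppose that \(\varphi\) has \(n\) quantifiers, and let \(\varphi_i(p_1,\dots,p_i)\) be the formula obtained by deleting the first \(i\) of them. Put \(A_0:=1\). Given \(A_i\), obtain \(A_{i+1}\) from Proposition \ref{prop:reflection}, applied to \(\varphi_{i+1}\) if \(Q_{i+1}=\exists\) and to \(\neg\varphi_{i+1}\) otherwise. Choose one set \(\mathcal{G}=\mathcal{G}(z,\log(1+1/k))\) on which all \(n\) conclusions hold. Let \(\varphi_i^g\) be \(\varphi_i\) with each quantifier \(Q_jp_j\) restricted to \(p_j\le A_j\|g\|\). Both \(\varphi_i^g\) and \(g\in\mathcal{G}\) are expressed by bounded formulas. By downward induction on \(i\), the structure \(\ZL\) satisfies
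\begin{equation}\tag{\(R_i\)}
\forall g\in\mathcal{G}\ \forall y\ \Bigl(\|y\|\le A_i\|g\|\rightarrow\bigl(\varphi_i(y)\leftrightarrow\varphi_i^g(y)\bigr)\Bigr).
\end{equation}
Hence (O3) includes \(\Cut_{B,r,K}(z)\), the sentence \(\forall g\in\mathcal{G}\ \varphi_0^g\), and the sentences
\begin{equation}\label{eq:agree}
\forall g,g'\in\mathcal{G}\ \forall y\ \Bigl(\|y\|\le A_i\min(\|g\|,\|g'\|)\rightarrow\bigl(\varphi_i^g(y)\leftrightarrow\varphi_i^{g'}(y)\bigr)\Bigr).
\end{equation}

Now work in any model of \(T_<(L)\). By (O2), the interpretation of \(\mathcal{G}\) is unbounded. We prove \((R_i)\) in this model by downward induction, the case \(i=n\) being trivial. Passing to negations if necessary, assume that \(Q_{i+1}=\exists\). Let \(g\in\mathcal{G}\) and \(\|y\|\le A_i\|g\|\). If \(\varphi_i^g(y)\) holds, then so does \(\varphi_i(y)\), by \((R_{i+1})\). Conversely, let \(p\) be a witness for \(\varphi_i(y)\), and choose \(g'\in\mathcal{G}\) with \(\|g'\|\ge\max(p,\|y\|)\). Then \((R_{i+1})\) gives \(\varphi_i^{g'}(y)\), and \eqref{eq:agree} gives \(\varphi_i^g(y)\). Thus \((R_0)\) holds. Since \(\mathcal{G}\) is non-empty and \(\varphi_0^g\) holds for all \(g\in\mathcal{G}\), the model satisfies \(\varphi\).
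\end{proof}

\subsection{Automatic Sets}

The strong Cobham theorem of \cite{HS} says that automatic sets in independent bases that are not ultimately periodic give an undecidable theory. We can now say exactly how undecidable it is. Ultimately periodic sets are definable in \((\N,+)\), so we may leave them out.

\begin{theorem}\label{thm:trichotomy}
For \(i\in\{1,\dots,n\}\), let \(X_i\subseteq\N\) be \(k_i\)-automatic and not ultimately periodic. Let \(T\) be the theory of \((\N,+,X_1,\dots,X_n)\).
\begin{enumerate}
\item If the \(k_i\) are pairwise multiplicatively dependent, then \(T\) is decidable.
\item If two of the \(k_i\) are multiplicatively independent and each \(X_i\) is definable in \((\N,+,k_i^{\N})\), then \(T\) has degree \(\mathbf{0}'\), and every definable set can be decided in polynomial time.
\item In all other cases, multiplication is definable and \(T\) has degree \(\mathbf{0}^{(\omega)}\).
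\end{enumerate}
\end{theorem}
\begin{proof}
The first case is Fact \ref{fact:automatic}(i). In the second case, Fact \ref{fact:automatic}(ii) shows that the structure is interdefinable with \((\N,+,k_1^{\N},\dots,k_n^{\N})\). The latter is bi-interpretable with \(\mathcal{Z}_{\{k_1,\dots,k_n\}}\) in the usual way, so Theorem \ref{thm:degree} and Corollary \ref{cor:ptime} apply.

In the remaining case, some \(X_i\) is not definable in \((\N,+,k_i^{\N})\), so \(V_{k_i}\) is definable by Fact \ref{fact:automatic}(iv). As multiplicative dependence is an equivalence relation, some \(k_j\) is independent of \(k_i\). By Fact \ref{fact:automatic}(ii) and (iii), the set \(k_j^{\N}\) and hence multiplication are definable. Since all \(X_i\) are computable, \(T\) is then Turing equivalent to true arithmetic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW} A. Baker and G. W\"ustholz, \emph{Logarithmic forms and group varieties}, J. Reine Angew. Math. \textbf{442} (1993), 19--62.

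\bibitem{BBS} J. Bell, A. Block Gorman, and C. Schulz, \emph{A dichotomy for \(k\)-automatic expansions of Presburger arithmetic}, Canad. J. Math. (2026), arXiv:2508.04851.

\bibitem{Bes} A. B\`es, \emph{Undecidable extensions of B\"uchi arithmetic and Cobham--Sem\"enov theorem}, J. Symbolic Logic \textbf{62} (1997), 1280--1296.

\bibitem{BHMV} V. Bruy\`ere, G. Hansel, C. Michaux, and R. Villemaire, \emph{Logic and \(p\)-recognizable sets of integers}, Bull. Belg. Math. Soc. \textbf{1} (1994), 191--238.

\bibitem{Buchi} J. R. B\"uchi, \emph{Weak second-order arithmetic and finite automata}, Z. Math. Logik Grundlagen Math. \textbf{6} (1960), 66--92.

\bibitem{Evertse} J.-H. Evertse, \emph{On sums of \(S\)-units and linear recurrences}, Compositio Math. \textbf{53} (1984), 225--244.

\bibitem{FM} H. Friedman and C. Miller, \emph{Expansions of o-minimal structures by sparse sets}, Fund. Math. \textbf{167} (2001), 55--64.

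\bibitem{HP} P. H\'ajek and P. Pudl\'ak, \emph{Metamathematics of first-order arithmetic}, Springer, 1993.

\bibitem{HRW} P. Hieronymi, M. Reitmeir, and X. Wang, \emph{Axiomatizations of Presburger arithmetic with predicates for powers}, 2026, arXiv:2602.19602.

\bibitem{HS} P. Hieronymi and C. Schulz, \emph{A strong version of Cobham's theorem}, Proc. STOC 2022, arXiv:2110.11858.

\bibitem{KLNOW} T. Karimov, F. Luca, J. Nieuwveld, J. Ouaknine, and J. Worrell, \emph{On the decidability of Presburger arithmetic expanded with powers}, 2024, arXiv:2407.05191.

\bibitem{KNO} T. Karimov, J. Nieuwveld, and J. Ouaknine, \emph{Rich sequences and decidability of arithmetic theories}, 2026, arXiv:2609.20415.

\bibitem{KNRS} B. Khoussainov, A. Nies, S. Rubin, and F. Stephan, \emph{Automatic structures: richness and limitations}, Log. Methods Comput. Sci. \textbf{3} (2007), no. 2.

\bibitem{PS} A. J. van der Poorten and H. P. Schlickewei, \emph{Additive relations in fields}, J. Austral. Math. Soc. Ser. A \textbf{51} (1991), 154--170.

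\bibitem{Presburger} M. Presburger, \emph{\"Uber die Vollst\"andigkeit eines gewissen Systems der Arithmetik ganzer Zahlen, in welchem die Addition als einzige Operation hervortritt}, Comptes Rendus du I Congr\`es des Math\'ematiciens des Pays Slaves, Warsaw, 1929, 92--101.

\bibitem{Reid} S. Reid, \emph{The \(\exists\forall\) fragment of Presburger arithmetic with two power predicates is undecidable}, 2026, arXiv:2612.19489.

\bibitem{Schulz} C. Schulz, \emph{Undefinability of multiplication in Presburger arithmetic with sets of powers}, 2022, arXiv:2209.11858.

\bibitem{Semenov} A. L. Sem\"enov, \emph{Decidability of monadic theories}, Mathematical Foundations of Computer Science 1984, Lecture Notes in Comput. Sci. 176, Springer, 1984, 162--175.

\bibitem{Shelah} S. Shelah, \emph{The monadic theory of order}, Ann. of Math. (2) \textbf{102} (1975), 379--419.

\bibitem{Villemaire} R. Villemaire, \emph{The theory of \(\langle\N,+,V_k,V_l\rangle\) is undecidable}, Theoret. Comput. Sci. \textbf{106} (1992), 337--349.

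\end{thebibliography}

\end{document}
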